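\documentclass{article}
\usepackage{a4wide,amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Prob}{{\bf P}}
\newcommand{\expect}{{\bf E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\eps}{\epsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\done}{\hfill$\square$}

\title{Percolation exponents directly from Cardy's formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof of the theorem of Smirnov and Werner that
near-critical site percolation on the triangular lattice has the
exponents $5/36$, $43/18$ and $4/3$. Apart from standard tools, the only
input is Cardy's formula in a fixed domain. We do not use SLE, any
previously known arm exponent, or Kesten's theorems on the separation
and near-critical stability of arms.
\end{abstract}

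{\bf MSC class.:} 60K35, 82B27, 82B43

\section{Introduction}

This note gives a direct route from Cardy's crossing formula to the
near-critical exponents of percolation.

Colour the hexagons of the honeycomb lattice independently, blue with
probability $p$ and yellow otherwise. Smirnov and Werner \cite{SW} proved
that the infinite blue cluster has density $(p-1/2)^{5/36+o(1)}$ as $p$
decreases to $1/2$. They also obtained the exponents of the mean cluster
size and of the correlation length. These values had been predicted by
physicists, whose work is surveyed in \cite{SW}. The proof has three
stages:

\begin{itemize}
\item Smirnov \cite{S} established Cardy's formula \cite{C1}. From it one
deduces that interfaces converge to Schramm's process $SLE_6$ \cite{Sch};
the details are in Camia and Newman \cite{CN}.
\item Lawler, Schramm and Werner \cite{LSW12,LSWone} computed exponents
of chordal and radial $SLE_6$. These are carried back to the lattice by
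means of a priori bounds and the gluing of arms. This gives the one-arm
exponent $5/48$ \cite{LSWone} and the four-arm exponent $5/4$ \cite{SW}.
\item Kesten \cite{K} showed that arms can be separated, and that their
probabilities stay comparable to the critical ones below the correlation
length. His scaling relations follow.
\end{itemize}

The most economical complete account that we know is Werner's course
\cite{W} together with Nolin \cite{N}. Stability has since received new
proofs by Garban, Pete and Schramm \cite{GPS} and by Duminil-Copin,
Manolescu and Tassion \cite{DMT}, and separation by Gassmann, Manolescu
and Mohanarangan \cite{GMM}. These works leave the three stages in place.

We keep Cardy's formula and replace the rest by two observations. First,
if Cardy's formula holds with a small error up to some scale, then both
arm exponents hold with a small error up to that scale. This is proved
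on the lattice, by induction on the number of hexagons in a domain, and
it does not require $p=1/2$. Second, the resulting bound on pivotal
sites and Russo's formula extend Cardy's formula to the next scale, until
the scale is about $|p-1/2|^{-4/3}$. The exponents are thus computed
directly at the parameter $p$, with no limit curve and no comparison
between the arm probabilities of two measures. The other tools are
Russo--Seymour--Welsh (RSW) theory, Harris' inequality, the estimates of
Koebe and Beurling, and the decision tree inequality of \cite{OSSS}.

Several ingredients are borrowed. Reading two moments of the Loewner
driving function from an observable is the method of \cite{LSWlerw},
applied to percolation in \cite{Sicm,W}. The eigenfunction for one arm
is that of \cite{LSWone}, where a maximum principle is used in the
continuum. The eigenfunction for four arms is the Calogero--Sutherland
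ground state; see Cardy \cite{C2} and Zhan \cite{Z}. Comparison with
strict sub- and supersolutions is the usual way to treat approximation
schemes \cite{BS}. Lemma~\ref{conformalrsw} is close to estimates in
\cite{KS}, and Lemma~\ref{inner} to estimates in \cite{CN,SS}. Pivotal
boxes are used to compare scales in \cite{DMT}, and our recursion
(\ref{recursion}) has the same form as the one in Kesten's separation
argument.

\section{Scaling relations}

We identify the sites of $\Z+e^{i\pi/3}\Z$ with closed hexagons. Let
$\mathcal C$ be the blue cluster of the origin, let
$\tau_p(x)=\Prob_p[x\in\mathcal C,\ |\mathcal C|<\infty]$, and put
$$
\theta(p)=\Prob_p[|\mathcal C|=\infty],\qquad
\chi(p)=\sum_x\tau_p(x),\qquad
\xi(p)^2=\frac1{\chi(p)}\sum_x|x|^2\tau_p(x).
$$
Let $\xi^*(p)$ be the limit of $-|x|/\log\tau_p(x)$ as $x\to\infty$ in a
fixed direction. Our bounds apply to the upper and lower limits, in
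every direction.

\begin{theorem}[Smirnov and Werner]\label{main}
As $p\to1/2$, from above in (i) and from either side in (ii)--(iv),
\begin{itemize}
\item[(i)] $\theta(p)=(p-1/2)^{5/36+o(1)}$,
\item[(ii)] $\chi(p)=|p-1/2|^{-43/18+o(1)}$,
\item[(iii)] $\xi(p)=|p-1/2|^{-4/3+o(1)}$,
\item[(iv)] $\xi^*(p)=|p-1/2|^{-4/3+o(1)}$.
\end{itemize}
\end{theorem}

Write $\|a+be^{i\pi/3}\|=\max(|a|,|b|)$. Let $\Lambda_m$ be the rhombus
$\{\|x\|\le m\}$, and $\pi(m)$ the probability that a blue path joins $0$
to its boundary. Fix a small absolute constant $\eps_0<1/4$. For
$0<|p-1/2|\le1/4$, let $L=L(p)$ be the least $m$ such that the majority
colour crosses $\Lambda_m$ from left to right with probability at least
$1-\eps_0$. It is finite and tends to infinity as $p\to1/2$.

Call a product measure {\em admissible} if each site is blue with a
probability between $p$ and $1-p$. Constants, such as $c$ and $C$, never
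depend on $p$ or on the admissible measure. We need two standard facts
from RSW theory \cite{Kbook,N}.

\begin{itemize}
\item[(R1)] Under an admissible measure, a parallelogram of bounded
aspect ratio and size $O(L)$ is crossed lengthwise by a prescribed colour
with probability at least $c$. Hence there is $\zeta\in(0,1)$ such that
a monochromatic path in $\Lambda_L$ crosses a given annulus with radii
$1\le r<r'$ with probability at most $C(r/r')^\zeta$.
\item[(R2)] Under $\Prob_p$, the probability that $\Lambda_m$ meets a
path of the minority colour of diameter at least $m/4$ is at most
$Ce^{-cm/L}$.
\end{itemize}
The second is the usual finite-size criterion: the probability $a_m$ that
the minority colour crosses an $m\times2m$ parallelogram the short way
satisfies $a_{2m}\le Ca_m^2$, and $a_L$ is small when $\eps_0$ is.

In Sections~\ref{arms} and~\ref{length} we prove that, as $p\to1/2$,
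\begin{equation}\label{L}
L=|p-1/2|^{-4/3+o(1)}
\end{equation}
and, under $\Prob_p$,
\begin{equation}\label{onearm}
\pi(m)=m^{-5/48}L^{o(1)}\quad\hbox{uniformly in }1\le m\le L.
\end{equation}
Theorem~\ref{main} follows from these by familiar constructions
(cf.\ \cite{K,N}), which we recall.

For $p>1/2$ we have $c\pi(L)\le\theta(p)\le\pi(L)$. For the lower bound,
apply Harris' inequality to a blue arm from $0$, a blue circuit in
$\Lambda_L\setminus\Lambda_{L/2}$, and an infinite blue path from
$\Lambda_{L/2}$ built from crossings of parallelograms of sizes $2^jL$.
The last two have probability at least $c$ by (R1) and (R2). This gives
(i).

Next, on both sides of $1/2$,
\begin{equation}\label{tau}
c\,\pi(L)^2e^{-C\|x\|/L}\le\tau_p(x)\le
C\,\pi\bigl(\min(\|x\|/4,L)\bigr)^2e^{-c\|x\|/L}.
\end{equation}
For the lower bound, take an arm and a circuit as above at both $0$ and
$x$. Link the circuits by $O(1+\|x\|/L)$ blue crossings of size $L$ along
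the segment $[0,x]$. Then enclose the region used by a yellow circuit
made of $O(1+\|x\|/L)$ such crossings.

For the upper bound, the event requires blue arms in two disjoint rhombi
about $0$ and $x$. If $p<1/2$, it also requires a blue crossing of
$\Lambda_{2\|x\|/3}\setminus\Lambda_{\|x\|/3}$, which is independent of
the arms. If $p>1/2$, it requires a yellow circuit around $0$ and $x$,
which is negatively correlated with them. When $\|x\|\ge L$, either
event has probability at most $Ce^{-c\|x\|/L}$ by (R2), summed over
dyadic sizes in the case of the circuit.

By (\ref{onearm}) and (\ref{tau}),
$\sum_x|x|^s\tau_p(x)=L^{s+43/24+o(1)}$ for $s=0,2$, and
$cL\le\xi^*(p)\le CL$. With (\ref{L}), this gives (ii)--(iv).

\section{Arm exponents}\label{arms}

In this section we derive the arm exponents from an approximate form of
Cardy's formula. Throughout, $\Prob$ is any admissible measure.

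A {\em domain} $D$ is the inside of a simple closed curve of the
honeycomb lattice, with all its hexagons in $\Lambda_L$. A {\em mark} is
a point of $\partial D$ that lies in only one hexagon of $D$; this
excludes finitely many points. A {\em marked domain}
$X=(D,v,x_1,\dots,x_k)$ has a centre $v$, which is a site of $D$, and
$k\in\{2,4\}$ marks in counterclockwise order. The boundary arc $A_j$
from $x_j$ to $x_{j+1}$ is called blue for odd $j$ and yellow for even
$j$.

For $k=2$, let $E(X)$ be the event that a blue path in $D$ joins $v$ to
$A_1$. For $k=4$ we call $X$ a {\em quad}, and $E(X)$ is the event that
a blue path in $D$ joins $A_1$ to $A_3$. It fails exactly when a yellow
path joins $A_2$ to $A_4$. A set of hexagons is {\em pivotal} if painting
it blue makes $E(X)$ hold and painting it yellow makes $E(X)$ fail.

Let $\phi$ map the unit disc conformally onto $D$, with $\phi(0)=v$ and
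$\phi'(0)=R>0$. Write $x_j=\phi(e^{i\alpha_j})$, where
$\alpha_1<\dots<\alpha_k<\alpha_{k+1}=\alpha_1+2\pi$. The {\em gap} of
$A_j$ is $\alpha_{j+1}-\alpha_j$. By Koebe's theorem,
$R/4\le{\rm dist}(v,\partial D)\le R$. We use Beurling's estimate in two
standard forms (see \cite[Chapter 3]{La}). Brownian motion from $v$
reaches distance $d$ within $D$ with probability at most $C(R/d)^{1/2}$,
and
\begin{equation}\label{beurling}
\diam\phi^{-1}(\Gamma)\le C(\diam\Gamma/R)^{1/2}
\quad\hbox{for connected }\Gamma\subset\overline D.
\end{equation}

Cardy's function is
$$
F(\alpha)=\Pi\left(
\frac{\sin\frac{\alpha_2-\alpha_1}2\,\sin\frac{\alpha_4-\alpha_3}2}
{\sin\frac{\alpha_3-\alpha_1}2\,\sin\frac{\alpha_4-\alpha_2}2}\right),
\qquad
\Pi(x)=\frac{\int_0^x(s(1-s))^{-2/3}\,ds}{\int_0^1(s(1-s))^{-2/3}\,ds}.
$$
A quad is {\em balanced} if all its gaps are at least $1/2$. Let
$H(\eps,R_0,n)$ be the statement that
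$$
|\Prob[E(X)]-F(\alpha)|\le\eps
$$
for all admissible measures and all balanced quads with $R_0\le R\le n$.

\begin{theorem}[Arm exponents]\label{armthm}
For every $\eta\in(0,1/10)$ and $\delta>0$ there is $\eps>0$ such that
$H(\eps,R_0,n)$ implies the following, with $c$, $C$ and $R_1$ depending
only on $\eta$, $\delta$ and $R_0$.
\begin{itemize}
\item[(a)] $cm^{-5/48-\eta}\le\pi(m)\le Cm^{-5/48+\eta}$ for
$1\le m\le\min(n/6,L)$.
\item[(b)] In every quad,
$\Prob[v\hbox{ is pivotal}]\le C\min(R,n)^{-5/4+\eta}$.
\item[(c)] In every quad with $R\le n$ and all gaps at least $\delta$,
the expected number of pivotal sites within distance $R_1$ of $v$ is at
least $cR^{-5/4-\eta}$.
\end{itemize}
\end{theorem}

We deduce this from three lemmas, proved in Section~\ref{exploration}.
Suppose that hexagons are revealed one at a time, each decision depending
only on the colours already seen. We say that $X$ has been {\em reduced}
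to $X'$ if $X'$ has the same centre, consists of unrevealed hexagons of
$D$, and $E(X)=E(X')$ given the revealed colours. A set in $X'$ is then
pivotal for $X'$ exactly when it is pivotal for $X$. Let $B_r=B_r(v)$ be
the set of hexagons meeting the open disc of radius $r$ about $v$. With
$\partial_j=\partial/\partial\alpha_j$, put
$$
\LL_j=3\partial_j^2+\sum_{i\ne j}\cot\frac{\alpha_i-\alpha_j}2\,\partial_i .
$$

\begin{lemma}[Drift]\label{drift}
Fix $\delta,\beta>0$, $\lambda\in[0,2]$ and a smooth function $g$ of the
gaps. There is $\eps>0$ such that $H(\eps,R_0,n)$ implies the following,
for some $R_*$ independent of $p$ and $n$. Suppose that $R_*\le R\le n$,
that all gaps are at least $\delta$, and that
$|(\LL_j+\lambda)g(\alpha)|\ge\beta$ for some $j$. Then $X$ can be
reduced to a random $X'$ with fewer hexagons so that
$\expect[R'^{-\lambda}g(\alpha')]-R^{-\lambda}g(\alpha)$ has the sign of
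$(\LL_j+\lambda)g(\alpha)$.
\end{lemma}

\begin{lemma}[Short arcs]\label{short}
For every $\kappa>0$ there are $\delta,r_0>0$ with the following
property. Suppose that $r\ge r_0$, that $D$ contains the disc of radius
$4r$ about $v$, and that $A_j$ has gap less than $\delta$. Then a
monochromatic path joins $A_j$ to a neighbour of $B_r$ with probability
at most $\kappa$. In particular, if $k=4$, then $B_r$ is pivotal with
probability at most $\kappa$.
\end{lemma}

\begin{lemma}[Changing the scale]\label{zoom}
Let $X$ be a quad containing the disc of radius $r$ about $v$. By
revealing hexagons outside $B_r$, one can either find that the colours
in $B_r$ have no effect on $E(X)$, or reduce $X$ to a quad $X'$ that
contains $B_r$ and has $r\le R'\le4(r+2)$. The second case occurs exactly
when $B_r$ is pivotal.
\end{lemma}

\subsection{Barriers and induction}

\paragraph{Two explicit functions.}
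Set
$$
\begin{array}{llll}
k=2:&Z=\sin^{1/3}(a/4),&V=1-\sin^{2/3}(a/2),&\lambda_2=5/48,\\[4pt]
k=4:&Z=\prod_{i<j}\sin^{1/3}\frac{\alpha_j-\alpha_i}2,&V=1+\sqrt Z,&
\lambda_4=5/4,
\end{array}
$$
where $a=\alpha_2-\alpha_1$. We claim that
\begin{equation}\label{eigen}
\LL_jZ=-\lambda_kZ\ \hbox{ for all }j,\qquad
\min_j\LL_jV\to-\infty\ \hbox{ as the smallest gap tends to }0.
\end{equation}
For $k=2$, both operators act as $3\partial_a^2+\cot(a/2)\partial_a$.
The first identity follows from $2\cot(a/2)=\cot(a/4)-\tan(a/4)$, and
$\LL_jV=\sin^{2/3}(a/2)\,(3-\cot^2(a/2))/6$.

For $k=4$, put $c_{ij}=\cot((\alpha_i-\alpha_j)/2)$ and
$b_i=\partial_i\log Z=\frac16\sum_{j\ne i}c_{ij}$. Every triple of
distinct indices satisfies $c_{ij}c_{il}+c_{ji}c_{jl}+c_{li}c_{lj}=-1$.
In
$$
\LL_jZ/Z=3b_j^2+3\partial_jb_j+\sum_{i\ne j}c_{ij}b_i,
$$
the squares $c_{ij}^2$ have coefficient $\frac1{12}-\frac14+\frac16=0$.
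The constant term of $3\partial_jb_j$ is $-3/4$, and each of the three
triples containing $j$ contributes $-1/6$. The total is $-5/4$. It
follows that $\LL_jV=-\sqrt Z\,(5+6b_j^2)/8$. The identity for triples
also gives $36\sum_jb_j^2=\sum_{i\ne j}c_{ij}^2-8$. If the smallest gap
$d$ is small, then $\max_jb_j^2\ge cd^{-2}$ and $\sqrt Z\ge cd$. This
proves (\ref{eigen}).

Since $V$ is bounded and $Z>0$, there is $K$ such that
$\min_j(\LL_j+\lambda)V\le KZ-1$ everywhere, for all $\lambda\in[0,2]$.
For $0<\beta\le\eta/K$, put
$$
g_\pm=Z\pm\beta V,\qquad\lambda_\pm=\lambda_k\mp\eta .
$$
At every $\alpha$, the minimizing index $j$ satisfies
\begin{equation}\label{barrier}
(\LL_j+\lambda_+)g_+\le-\beta,\qquad(\LL_j+\lambda_-)g_-\ge\beta .
\end{equation}
Fix $\beta$ so small that $g_-\ge c>0$ when all gaps are at least
$\min(\delta,1)$. Note that $g_+$ lies between two positive constants.

\paragraph{Lower bounds.}
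Let $u(X)$ be $\Prob[E(X)]$ if $k=2$, and the expected number in (c) if
$k=4$. Then $u(X)\ge\expect[u(X')]$ under any reduction. We prove by
induction on the number of hexagons that
\begin{equation}\label{lower}
u(X)\ge cR^{-\lambda_-}g_-(\alpha)\quad\hbox{whenever }R\le n .
\end{equation}
Take $\delta'$ small. If some gap is less than $\delta'$, then $g_-<0$
and there is nothing to prove, unless $k=2$ and $a>2\pi-\delta'$. In
that case, move $x_2$ so that $a\in[2\pi-2\delta',2\pi-\delta']$. This
lowers $u$ and raises $g_-$, which is decreasing near $2\pi$. So we may
assume that all gaps are at least $\delta'$.

If $R\ge R_*$, then (\ref{lower}) follows from Lemma~\ref{drift},
(\ref{barrier}) and the induction hypothesis. If $R<R_*$, Beurling's
estimate gives a constant $R_1$ such that every arc can be reached from
$v$ through the set $T$ of sites of $D$ within distance $R_1$ of $v$.
Then $T$ is pivotal in every configuration. For $k=4$, changing its
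sites one at a time shows that some colouring of $T$ makes one of them
pivotal. Thus $u(X)\ge4^{-|T|}$ for both values of $k$. As $R\ge1/2$,
this gives (\ref{lower}) if $c$ is small.

\paragraph{Upper bounds.}
Now let $u(X)$ be $\Prob[E(X)]$ if $k=2$, and
$\Prob[v\hbox{ is pivotal}]$ if $k=4$. Then $u(X)=\expect[u(X')]$ under
any reduction. We prove by the same induction that
\begin{equation}\label{upper}
u(X)\le MR^{-\lambda_+}g_+(\alpha)\quad\hbox{whenever }R\le n .
\end{equation}
We choose a new small $\delta'$ below. The constant $M$ is chosen last,
so that (\ref{upper}) is trivial unless $R$ is large. If all gaps are at
least $\delta'$, we again use Lemma~\ref{drift} and (\ref{barrier}). Two
cases remain.

Suppose that some gap is less than $\delta'$, and that it is the gap of
$A_1$ if $k=2$. Put $r=R/16$. For $k=4$, Lemmas~\ref{short}
and~\ref{zoom} give $u(X)\le\kappa\max u(X')$, over smaller quads with
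$R'\ge r$. For $k=2$, the event $E(X)$ requires a blue arm from $v$ to
the boundary of $v+\Lambda_{r/2}\subset B_r$. It also requires,
independently, a blue path outside $B_r$ from a neighbour of $B_r$ to
$A_1$. Hence $u(X)\le2\kappa\max u(X')$, where $X'$ is this rhombus with
one half of its boundary blue, and $R'\ge r/4$. In both cases the
induction hypothesis gives
$$
u(X)\le2\cdot64^2\,\kappa\,MR^{-\lambda_+}\sup g_+ .
$$
This implies (\ref{upper}) if $\kappa$, and accordingly $\delta'$, is
small.

Finally, suppose that $k=2$ and $a>2\pi-\delta'$. Since
$g_+(2\pi)-g_+(2\pi-s)\ge cs^{2/3}$ for small $s$, we can fix an integer
$q\ge2$, and then $\delta'<2\pi/q$, such that
$g_+(2\pi-2\pi/q)\le(1-1/q)g_+(a)$ for all these $a$. Cut $\partial D$
at marks into $q$ arcs of gap $2\pi/q$. The $q$ events ``a blue path
joins $v$ to this arc, and none joins $v$ to the complementary arc'' are
disjoint. So one of the complementary arcs, taken as the blue arc of a
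marked domain $X'$ on $D$, satisfies
$$
u(X')\ge(1-1/q)\,\Prob[\hbox{a blue path joins $v$ to }\partial D]
\ge(1-1/q)\,u(X).
$$
Both gaps of $X'$ exceed $\delta'$, so (\ref{upper}) is already proved
for $X'$. It follows for $X$.

\paragraph{Proof of Theorem~\ref{armthm}.}
For (a), apply (\ref{lower}) and (\ref{upper}) to $\Lambda_m$ with either
half of its boundary blue; here $a=\pi$ and $cm\le R\le6m$. Part (c)
follows from (\ref{lower}). Part (b) follows from (\ref{upper}) if
$R\le n$. If $R>n$, first apply Lemma~\ref{zoom} with $r=n/16$. \done

\subsection{The exploration}\label{exploration}

\paragraph{One step.}
Let $h$ be the hexagon of $D$ that contains $x_1$. It touches both arcs
that end at $x_1$. Each component $D'$ of $D\setminus h$ is a domain,
bounded by an arc $\sigma$ of $\partial h$ and an arc of $\partial D$,
and the ends of $\sigma$ are marks of $D'$. A {\em step at $x_1$} reveals
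$h$, keeps one component $D'$, and gives $\sigma$ the colour of $h$. The
rest of $\partial D'$ keeps its colours.

Let $X$ be a quad, ignoring its centre, and say that $h$ is blue. If $h$
touches $A_3$, then $E(X)$ is decided. Otherwise we keep the component
bordered by $A_3$, and get a quad $X'$. A blue path from $A_3$ can leave
$D'$ only through $h$, and $h$ touches $A_1$, so $E(X)=E(X')$. If $h$ is
yellow, we argue in the same way with yellow paths from $A_2$. For $k=2$
we only take steps in which $x_2\notin h$ and the component of $v$
borders $x_2$. We keep that component, and the argument applies to blue
paths from $v$. Steps at the other marks are defined symmetrically.

\paragraph{Proof of Lemma~\ref{zoom}.}
Take steps as long as some mark lies in a hexagon outside $B_r$. Stop
early if $E(X)$ is decided or the connected set $B_r$ is discarded; its
colours then have no effect. Otherwise we end with all four marks in
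hexagons of $B_r$. Then $B_r$ touches all four arcs, so it is pivotal,
and Koebe's theorem bounds $R'$. \done

\paragraph{The effect of a step on the angles.}
Suppose that $R$ is large and all gaps are at least $\delta$. Let $D'$
be the component of $v$ in $D\setminus h$, and $\tilde\phi$ its
normalized conformal map. Put $f=\phi^{-1}\circ\tilde\phi$ and
$\Delta t=\log(R/R')$. By (\ref{beurling}), both $\phi^{-1}(h)$ and the
arc $J=\tilde\phi^{-1}(\sigma)$ have diameter $O(R^{-1/2})$. So on the
unit circle, $-\log|f|$ is non-negative, is $O(R^{-1/2})$ on $J$, and
vanishes elsewhere. Schwarz's integral formula gives
$$
-\log\frac{f(w)}w=\int\frac{e^{ib}+w}{e^{ib}-w}\,d\mu(b),
$$
where $\mu$ is a positive measure on $J$ of mass $\Delta t=O(1/R)$.
Taking imaginary parts, we find that $f(e^{ia'})=e^{ia}$ for
$e^{ia'}\notin J$, where
$$
a'-a=\int\cot\frac{a'-b}2\,d\mu(b).
$$
Points at distance more than $R^{-1/2}$ from $J$ thus move by
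$O(R^{-1/2})$. So the image of the complement of $J$ contains the whole
circle, except for points within $O(R^{-1/2})$ of $J$. It misses
$e^{i\alpha_1}$, because $x_1\in h$. Hence $J$ is within $O(R^{-1/2})$
of $e^{i\alpha_1}$, the other marks survive, and $D'$ is the component
kept by the step. Moreover,
\begin{equation}\label{loewner}
\Delta\alpha_1=O(R^{-1/2}),\qquad
\Delta\alpha_i=\Delta t\,\Bigl(\cot\frac{\alpha_i-\alpha_1}2
+O(R^{-1/2})\Bigr)\quad(i\ne1),
\end{equation}
with constants depending on $\delta$.

\paragraph{Proof of Lemma~\ref{drift}.}
We treat $j=1$. The other marks are handled by relabelling and, if
necessary, exchanging the colours, which preserves admissibility. Let
$s$ be small, $\eps=s^3$ and $R_*=\max(2R_0,s^{-4})$. Implied constants
below depend only on $\delta$ and $g$.

Take steps at $x_1$. Write $W$ for the total change of $\alpha_1$ and
$t$ for the total decrease of $\log R$, and stop as soon as
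$W^2+t\ge s^2$. By (\ref{loewner}), up to and including that step we have
$W^2+t\le2s^2$, all angles have moved by $O(s)$, and all gaps exceed
$\delta/2$. For $i\ne1$, the angle $\alpha_i$ has moved by
$t\cot((\alpha_i-\alpha_1)/2)+O(s^3)$. Taylor's formula at $\alpha$ gives
\begin{equation}\label{taylor}
e^{\lambda t}g(\alpha')-g(\alpha)
=W\,\partial_1g+\tfrac12(W^2-6t)\,\partial_1^2g
+t\,(\LL_1+\lambda)g+O(s^3).
\end{equation}

These steps do not depend on the other marks. They therefore also reduce
two auxiliary quads with the same $D$, $v$ and $x_1$. In the coordinate
$y=\tan((\,\cdot-\alpha_1)/2)$, with $\alpha_1$ frozen at its initial
value, place their marks at $(0,1,\infty,-2)$ and $(0,2,\infty,-1)$. (If
one of these points is not a mark, move its angle by less than $s^3$.)
Both quads are balanced before and after the exploration, so
$H(\eps,R_0,n)$ gives $|\expect[F(\alpha')]-F(\alpha)|\le2s^3$ for each.

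At these two configurations,
$$
\LL_1=\frac34\partial_{y_1}^2+\sum_{i=2,4}\frac{1+y_i^2}{2y_i}\partial_{y_i},
\qquad F=\Pi(x),\qquad x=\frac{y_2-y_1}{y_2-y_4}.
$$
The equation $3x(1-x)\Pi''+2(1-2x)\Pi'=0$ gives $\LL_1F=0$. Also
$\partial_1F=-\Pi'(x)/6$ and $\partial_1^2F=\Pi''(x)/36$, with $x=1/3$
or $2/3$. The two values of $\Pi'$ are equal, the two values of $\Pi''$
are opposite, and none is zero. Apply (\ref{taylor}) to $F$ with
$\lambda=0$, take expectations, and add and subtract the two resulting
equations. We obtain
$$
\expect[W]=O(s^3),\qquad\expect[W^2-6t]=O(s^3).
$$
Since $W^2+t\ge s^2$, it follows that $\expect[t]\ge s^2/8$. The
expectation of (\ref{taylor}) for $g$ is
$\expect[t]\,(\LL_1+\lambda)g+O(s^3)$, which has the required sign when
$s$ is small. \done

\paragraph{RSW in conformal coordinates.}
The following estimate gives Lemma~\ref{short} and will be used again.

\begin{lemma}\label{conformalrsw}
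For all $\rho,\kappa\in(0,1)$ there is $\delta>0$ such that, for $R$
large enough and $|z|=1$, a monochromatic path in $D$ meets both
$\phi(\{|w-z|\le\delta\})$ and $\phi(\{|w-z|\ge\rho\})$ with probability
at most $\kappa$.
\end{lemma}

\noindent{\em Proof.}
Let $d$ be the least diameter of the crosscuts $\phi(\{|w-z|=s\})$ for
$\delta\le s\le\rho$. Let $\ell$ be the diameter of the union of the
hexagons of such a path. This union meets every crosscut. So one disc of
radius $\ell+d$ contains a length at least $d/2$ of each of them. By the
Cauchy--Schwarz inequality, $(d/2)^2\le\pi s\int|\phi'|^2|dw|$, where the
integral is over the part of $\{|w-z|=s\}$ mapped into this disc.
Integrating against $ds/s$ gives
$$
(d/2)^2\log(\rho/\delta)\le\pi^2(\ell+d)^2 .
$$
Also $\ell\ge c(\rho-\delta)^2R$ by (\ref{beurling}). Thus
$\ell/\max(d,1)$ is as large as we wish. The path meets a fixed crosscut
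of diameter $d$, so it crosses a fixed annulus with a large ratio of
radii, and (R1) applies. \done

\medskip
In the setting of Lemma~\ref{short} we have $R\ge4r$, and by Schwarz's
lemma $\phi^{-1}$ maps $B_r$ and its neighbours into $\{|w|\le1/2\}$. So
that lemma follows with $z=e^{i\alpha_j}$ and $\rho=1/2$.

\section{The characteristic length}\label{length}

We now prove (\ref{L}) and (\ref{onearm}). We regard $\Lambda_N$ as a
quad with its marks on the two diagonals. By symmetry, its gaps seen
from $0$ all equal $\pi/2$. We use two facts, proved in the subsections
below.

\begin{theorem}[Cardy's formula near the critical point]\label{cardy}
For every $\eta\in(0,1/10)$ and $\eps>0$ there are $R_0$ and $c_0>0$ such
that $H(\eps,R_0,n)$ holds for $n=c_0|p-1/2|^{-1/(3/4+\eta)}$.
\end{theorem}

\begin{lemma}[Pivotal discs]\label{discs}
If $N\le L$ and $1\le r\le N/20$, then under every admissible measure
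$$
S(r):=\sum_{v\in\Lambda_{N/2}}\Prob[B_r(v)\hbox{ is pivotal for }\Lambda_N]
\ge c\,r^2(N/r)^\zeta .
$$
\end{lemma}

Fix $0<\eta<\zeta/10$, and put $\lambda=5/4+\eta$ and
$\kappa=4^{-4/\eta}$. Choose, in this order, $\delta$ and $r_0$ from
Lemma~\ref{short}, $\eps\le1/4$ from Theorem~\ref{armthm}, and $R_0$ and
$n$ from Theorem~\ref{cardy}. We claim that, for $p$ close to $1/2$,
\begin{equation}\label{sandwich}
n/6\le L\le Cn^{1+3\eta/\zeta}.
\end{equation}
If $L<n/6$, then $H(\eps,R_0,n)$ applies to $\Lambda_L$. Its crossing
probability is then within $1/4$ of $1/2$, contrary to the definition of
$L$.

For the upper bound, assume $L\ge n$ and put
$N=\min(L,\lfloor n^2\rfloor)$. Work under $\Prob_q$, for $q$ between
$1/2$ and $p$, and let $I$ be the expected number of pivotal sites of
$\Lambda_N$. For $v\in\Lambda_{N/2}$ and $r_0\le r\le n/20$, apply
Lemma~\ref{zoom} with centre $v$ and radius $4r$. If it produces a quad
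$X'$, then the expected number of pivotal sites of $X'$ within distance
$R_1$ of $v$ is at least
$$
c\,r^{-\lambda}\bigl(\Prob_q[B_r(v)\hbox{ is pivotal for }X']-\kappa\bigr).
$$
Indeed, Theorem~\ref{armthm}(c) gives this if all gaps of $X'$ are at
least $\delta$. Otherwise the bracket is not positive, by
Lemma~\ref{short}. Taking expectations and summing over $v$, we get
\begin{equation}\label{recursion}
S(r)\le Cr^\lambda I+\kappa S(4r).
\end{equation}
Iterate this from $r=n^{1-\eta}$ until the radius exceeds $n/20$. The
terms in $I$ form a geometric series of ratio $4^\lambda\kappa<1/2$. The
last term is bounded, because its coefficient is at most
$(n^\eta/20)^{-4/\eta}$ and $S\le Cn^4$. Thus $S(r)\le Cr^\lambda I+C$
for $r=n^{1-\eta}$, and Lemma~\ref{discs} yields
$$
I\ge c\,r^{3/4-\eta}(N/r)^\zeta\ge c\,n^{3/4-2\eta}(N/n)^\zeta .
$$
By Russo's formula, $I$ is the derivative in $q$ of a probability.
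Integrating between $1/2$ and $p$, and using $|p-1/2|=cn^{-3/4-\eta}$,
we find $(N/n)^\zeta\le Cn^{3\eta}$. For large $n$ this forces $N=L$,
and (\ref{sandwich}) follows.

Since $\eta$ is arbitrary, (\ref{sandwich}) proves (\ref{L}).
Theorem~\ref{armthm}(a) gives $\pi(m)=m^{-5/48}L^{O(\eta)}$ for
$m\le n/6$. By (R1) and Harris' inequality, $c\pi(m)\le\pi(2m)\le\pi(m)$
for $m\le L$, with an absolute constant $c$. So (\ref{sandwich}) extends
the estimate to all $m\le L$. This proves (\ref{onearm}).

\subsection{Cardy's formula, scale by scale}

For a quad $X$ and small $\delta$, let $G$ be the event that a connected
blue subset of $\phi(\{|w|\le1-\delta\})$ joins the images of the arcs of
$\{|w|=1-\delta\}$ with arguments in $[\alpha_1,\alpha_2]$ and in
$[\alpha_3,\alpha_4]$.

Smirnov's theorem (\cite{S}; see also \cite[Chapter 7]{BR}) concerns a
fixed Jordan domain with four marked boundary points; we only need
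piecewise smooth domains. It states that at $p=1/2$, as the mesh tends to
$0$, the crossing probability tends to $F(\alpha)$, where
$e^{i\alpha_j}$ are the images of the marked points under a conformal
map onto the unit disc. It implies that, for fixed $\delta$,
\begin{equation}\label{smirnov}
\Prob_{1/2}[G]-F(\alpha)\to0
\quad\hbox{as $R\to\infty$, uniformly over balanced quads.}
\end{equation}
Indeed, by Koebe's theorems, any sequence of quads has a subsequence
along which $\alpha$ converges and $(\phi-v)/R$ converges locally
uniformly to a conformal map. The event $G$ is then eventually squeezed
between the crossing events of two fixed domains, scaled by $R$. One is
slightly longer and thinner than the limit, the other slightly shorter
and wider, and their moduli are arbitrarily close.

\begin{lemma}[Removing the boundary layer]\label{inner}
For every $\eps>0$ there is $\delta>0$ such that
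$\Prob[E(X)\triangle G]\le\eps$ for all admissible measures and all
balanced quads with $R$ large enough.
\end{lemma}

\noindent{\em Proof.}
Measure distances in the unit disc. By (\ref{beurling}), we may assume
that all hexagons have diameter at most $\delta$. Let $\Sigma_j$ be the
connected set of hexagons of $D$ that meet the image of
$\{1-\delta\le|w|\le1,\ \alpha_j\le\arg w\le\alpha_{j+1}\}$. If $G$
holds, painting $\Sigma_1$ and $\Sigma_3$ blue makes $E(X)$ hold. If $G$
fails, painting $\Sigma_2$ and $\Sigma_4$ yellow makes $E(X)$ fail. By
symmetry, it suffices to bound by $\eps/4$ the probability that painting
$\Sigma_3$ blue creates a crossing, whether or not $\Sigma_1$ has already
been painted blue. We only use upper bounds on yellow paths, so both
cases are treated together.

Take steps at $x_1$ until $E(X)$ is decided, in which case $\Sigma_3$ has
no effect, or until the hexagon $h$ at the moving mark belongs to
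$\Sigma_3$. In the latter case the current quad $X'$ still has the arc
$A_3$ and contains $\Sigma_3$, and its second arc is part of $A_2$. Let
$T\subset\Sigma_3$ consist of the hexagons along a radial segment from
$h$ to a point $z\in A_3$, of length at most $\delta$. It lies within
$2\delta$ of $z$. Painting $T$ blue makes $E(X')$ hold, and hence $E(X)$.
So if $E(X)$ fails, then $X$ and $X'$ both have yellow crossings that
meet $T$.

If $z$ is within $\rho$ of $x_3$, the crossing of $X$ joins the
$(\rho+2\delta)$-neighbourhood of $x_3$ to $A_4$. By
Lemma~\ref{conformalrsw}, this has probability at most $\eps/8$ for
small $\rho$ and $\delta\le\rho$. Otherwise $z$ is at distance at least
$\rho$ from $A_2$. The crossing of $X'$ then joins the
$2\delta$-neighbourhood of $z$ to $A_2$ through unrevealed hexagons. By
the same lemma, this has conditional probability at most $\eps/8$ when
$\delta$ is small. \done

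\paragraph{Proof of Theorem~\ref{cardy}.}
We may decrease $\eps$ so that Theorem~\ref{armthm}(b) applies. Choose
$\delta$ and $R_0$ such that the errors in Lemma~\ref{inner} and in
(\ref{smirnov}) are at most $\eps/5$ for $R\ge R_0$. The statement
$H(\eps,R_0,n)$ is vacuous for $n=R_0/2$. Suppose that it holds for some
$n$. Let $\Prob$ be admissible, and let $X$ be a balanced quad with
$\max(n,R_0)\le R\le2n$.

Let $\Prob^*$ agree with $\Prob$ on the hexagons that meet
$\phi(\{|w|\le1-\delta\})$, and with $\Prob_{1/2}$ elsewhere. Since
$\Prob^*[G]=\Prob[G]$, we have
$$
|\Prob[E(X)]-\Prob^*[E(X)]|\le2\eps/5,\qquad
|\Prob_{1/2}[E(X)]-F(\alpha)|\le2\eps/5 .
$$
By Koebe's theorems, $\Prob^*$ and $\Prob_{1/2}$ differ on at most $CR^2$
sites, all at distance at least $cR$ from $\partial D$ if $R_0$ is large.
Interpolate the parameters linearly; the intermediate measures are
admissible. Russo's formula and Theorem~\ref{armthm}(b), with each of
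these sites as centre, give
$$
|\Prob^*[E(X)]-\Prob_{1/2}[E(X)]|\le C\,|p-1/2|\,n^{3/4+\eta},
$$
with $C$ independent of $n$. As long as the right side is at most
$\eps/5$, we conclude that $H(\eps,R_0,2n)$ holds. The theorem follows by
induction. \done

\subsection{Pivotal discs}

It remains to prove Lemma~\ref{discs}. We use the two-function
inequality of O'Donnell, Saks, Schramm and Servedio
\cite[Section 3.3]{OSSS}. On a finite product probability space, let $f$
take values in $[-1,1]$ and be computed by an algorithm that reads
coordinate $i$ with probability $d_i$. Then, for every real function $g$,
\begin{equation}\label{osss}
{\rm Cov}(f,g)\le\sum_id_i\,\expect|g(\omega)-g(\omega^i)|,
\end{equation}
where $\omega^i$ is $\omega$ with coordinate $i$ resampled.

Partition the sites of $\Lambda_{N/2}$ into blocks of diameter less than
$r$, each with at least $cr^2$ sites. The coordinates are the colourings
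of these blocks and of the remaining sites. Let $f$ be the indicator of
$E(\Lambda_N)$, computed by steps at $x_1$, and let $g$ be its
conditional expectation given the colours in $\Lambda_{N/2}$. By
induction on the steps, every hexagon that they reveal is joined to
$\partial\Lambda_N$ by a path of its own colour. By (R1), each block is
therefore read with probability at most $C(r/N)^\zeta$. The other
coordinates do not affect $g$. So (\ref{osss}) and Jensen's inequality
give
$$
{\rm Var}(g)={\rm Cov}(f,g)
\le C(r/N)^\zeta\sum_{\hbox{\scriptsize blocks }B}\Prob[B\hbox{ is pivotal}]
\le C(r/N)^\zeta r^{-2}S(r),
$$
where we used that $B\subset B_r(v)$ for every $v\in B$.

Finally, we check that ${\rm Var}(g)\ge c$. Let $f^+$ and $f^-$ be the
values of $f$ after painting $\Lambda_{N/4}$ blue and yellow
respectively. Let $O^+$ and $O^-$ be the events that a blue, respectively
yellow, circuit in $\Lambda_{N/2}\setminus\Lambda_{N/4}$ surrounds
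$\Lambda_{N/4}$. Both have probability at least $c$. On $O^\pm$ we have
$f=f^\pm$, so Harris' inequality gives
$$
\expect[g\mid O^+]-\expect[g\mid O^-]\ge\expect[f^+]-\expect[f^-]
=\Prob[\Lambda_{N/4}\hbox{ is pivotal}]\ge c .
$$
The last bound is (R1), applied in four disjoint parallelograms that
join the sides of $\Lambda_{N/4}$ to those of $\Lambda_N$. This proves
Lemma~\ref{discs} and completes the proof of Theorem~\ref{main}. \done

\section{Some open questions}

We end with two questions about the method.

\begin{enumerate}
\item The paper \cite{SW} also determines the half-plane and
polychromatic exponents for any number of arms, which we have neither
used nor reproved. With $k$ angles, the computation leading to
(\ref{eigen}) gives the eigenvalue $(k^2-1)/12$ for the product of
sines. Does the induction extend to all $k$, including odd $k$?
\item Sharp asymptotics for critical arm probabilities are obtained in
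\cite{DGLZ} with the help of SLE. Can a rate of convergence in Cardy's
formula, and barriers with $\beta$ depending on $R$, give
Theorem~\ref{main} up to constant factors?
\end{enumerate}

\end{document}
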